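\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\vv}{\mathsf{v}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Energy-minimal diffeomorphisms in any connectivity]{Energy-minimal diffeomorphisms between finitely connected domains}
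\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the Dirichlet energy of homeomorphisms between planar domains of any finite connectivity $k$, with free boundary values and no boundary regularity.

\smallskip
{\it In every homotopy class of homeomorphisms from subdomains of $\Omega$ onto $\Omega^*$ there is one of least energy. It is a harmonic diffeomorphism, unique up to a conformal change of variable. Unless it is conformal, its domain is $\Omega$ with finitely many analytic slits removed.}

\smallskip
For $k=2$ there are no slits, and this is the theorem of Iwaniec, Koh, Kovalev and Onninen. For $k\ge3$ slits cannot be avoided, which disproves a conjecture of these authors. We also compute the infimum of the energy on $\Omega$ itself by a duality formula involving measured foliations, prove uniqueness of energy-minimal diffeomorphisms in each homotopy class, and classify all of them when $\partial\Omega^*$ is purely unrectifiable.
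\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ and $\Omega^*$ be bounded $k$-connected domains in $\C$, where $2\le k<\infty$. We always assume that no boundary component is a single point, and we assume nothing else about the boundaries. All homeomorphisms are sense-preserving. The problem is to minimize the Dirichlet energy
\[
\E[h]=\int_\Omega\abs{Dh}^2=2\abs{\Omega^*}+4\int_\Omega\abs{h_{\bar z}}^2
\]
among homeomorphisms of $\Omega$ onto $\Omega^*$, with the boundary values left free. A minimizer takes the place of the Riemann mapping when the domains are not conformally equivalent. It need not exist, even for circular annuli, because a minimizing sequence may press part of $\Omega$ into $\partial\Omega^*$ \cite{AIM}.

Iwaniec, Koh, Kovalev and Onninen \cite{IKKO} proved that for $k=2$ a minimizing diffeomorphism exists whenever $\Mod\Omega\le\Mod\Omega^*$. They conjectured that for every $k$ one exists if $\Omega\subset\Omega^*$ and the inclusion is a homotopy equivalence \cite[Conjecture 11.4]{IKKO}. Kalaj \cite{Ka} extended their theorem to doubly connected surfaces. For Lipschitz targets of any connectivity, Iwaniec and Onninen \cite{IO} obtained a minimizer among limits of homeomorphisms, which may fail to be injective. Their uniqueness theorem, and their characterization of minimizers by the Hopf differential, are for $k=2$. Martin and Yao \cite{MY} recently proved that $L^p$-extremal mappings between Riemann surfaces are diffeomorphisms, in a setting with no free boundary. For $k\ge3$ we know of no earlier existence theorem for energy-minimal diffeomorphisms of the free boundary problem, outside the conformal case.

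Our main result holds for every pair of domains. Call a subdomain $G\subset\Omega$ \emph{full} if the inclusion is a homotopy equivalence. Two homeomorphisms from full subdomains onto $\Omega^*$ are \emph{homotopic} if their inverses are homotopic as maps into $\Omega$.

\begin{theorem}\label{main}
Fix a homotopy class. Among all homeomorphisms $h\colon G\to\Omega^*$ in this class, where $G$ ranges over the full subdomains of $\Omega$, there is one of least energy. It is a harmonic diffeomorphism and is unique up to a conformal change of variable. Either $h$ is conformal, or $\Omega\setminus G$ is a finite, possibly empty, union of analytic arcs. These arcs form trees attached to $\partial\Omega$, with at most $2k-4$ free ends in all.
\end{theorem}

Apart from uniqueness, the theorem remains true when all homotopy classes compete. Since $\E[f^{-1}]=\int\abs{Df}^2/J_f$ for homeomorphisms of integrable distortion \cite{HKO}, it also provides an embedding of $\Omega^*$ in $\Omega$ with least mean distortion.

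The conformal alternative occurs exactly when $\Omega^*$ embeds conformally in $\Omega$ within the class. For $k=2$ there are no slits, so we recover the theorem of \cite{IKKO} for nondegenerate domains. If $\Omega$ is a proper full subdomain of $\Omega^*$, the Schwarz lemma excludes the conformal alternative in the class of the inclusion. Thus the conjecture of \cite{IKKO} is true once finitely many slits are allowed. Without slits it is false.

\begin{theorem}\label{counter}
For every $k\ge3$ there are $k$-connected domains $\Omega\Subset\Omega^*$, bounded by circles and with $\Omega$ full in $\Omega^*$, such that no homeomorphism of $\Omega$ onto $\Omega^*$ minimizes the energy, either among all homeomorphisms or in the class of the inclusion.
\end{theorem}

The problem on $\Omega$ itself is treated in the theorems of \S\ref{statements}. We compute its infimum for every pair of domains, as a maximum over measured foliations. We prove uniqueness of minimizing diffeomorphisms and characterize them by the Hopf differential in every connectivity. We then classify the minimizers that are stretched across the boundary at least as much as along it. They correspond to the foliations that fit into $\Omega^*$ in an explicit Euclidean sense, and for purely unrectifiable $\partial\Omega^*$ there are no others. Finally, we settle the other conjecture of \cite{IKKO} on higher connectivity, which concerns flattened targets.

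These results have models in Teichm\"uller theory. Theorem~\ref{main} is an $L^1$ counterpart of Ioffe's theorem on extremal quasiconformal embeddings \cite{Io}; see also \cite{FB,KPT}. The duality formula corresponds to the extremal length formulas of Kerckhoff \cite{Ke} and of Kahn, Pilgrim and Thurston \cite{KPT}. On closed surfaces, harmonic diffeomorphisms were shown to be minimizing by Coron and H\'elein \cite{CH}, and Wolf \cite{Wo} parametrized those with a fixed target by measured foliations. In \S\ref{classification} we use Tholozan's idea \cite{Th} of minimizing a difference of two energies on Teichm\"uller space.

Here is the plan. The length--area method (\S\ref{foliations}) gives a lower bound for the energy with an explicit remainder (\S\ref{inequality}), which accounts for all the uniqueness statements. Harmonic replacement turns a minimizing sequence into a diffeomorphism defined on a subdomain (\S\ref{compactness}). When that subdomain is optimal, its Hopf differential extended by zero is holomorphic in $\Omega$, and this produces the slits (\S\ref{existence}). The classification is in \S\ref{classification}. In \S\ref{duality} we show that the lower bound is exact, by minimizing under a bound on the dilatation and then removing the bound. The nonexistence results are in \S\ref{nonexistence}.

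\section{Statements}\label{statements}

We keep $\Omega^*$ fixed. A \emph{marked domain} is a domain $\Omega$ with a homotopy class of homeomorphisms onto $\Omega^*$. Full subdomains inherit the marking. Marked domains modulo conformal equivalence form the reduced Teichm\"uller space $\T$, of dimension $3k-6$ for $k\ge3$ and $1$ for $k=2$. Every class contains a quasiconformal map, and such maps have finite energy. Unless stated otherwise, homeomorphisms onto $\Omega^*$ lie in $W^{1,2}$ and in the given class. We write $\EE(\Omega)$ for the infimum of their energies on $\Omega$, and call $h$ \emph{energy-minimal} if $\E[h]=\EE(\Omega)$.

The problem is conformally invariant in $\Omega$, so we take $\Omega$ to be bounded by circles whenever its boundary is involved. The \emph{Hopf differential} of $h$ is $\Phi_h=4h_z\overline{h_{\bar z}}$. Let $Q(\Omega)$ be the finite-dimensional space of functions $q$ holomorphic on $\overline\Omega$ such that $q\,dz^2$ is real along $\partial\Omega$, and put $\norm q=\int_\Omega\abs q$. We write $q\le0$ or $q<0$ on $\partial\Omega$ when $q\,dz^2$ has that sign along the boundary. An arc is \emph{horizontal} if $q\,dz^2\ge0$ along it, and \emph{vertical} if $q\,dz^2\le0$.

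A \emph{curve} in a domain is a locally rectifiable loop or crosscut. Here a crosscut is a path that leaves every compact set at both ends, and self-intersections are allowed. Loops are taken up to free homotopy and crosscuts up to proper homotopy. The marking identifies the classes of curves in $\Omega$ and in $\Omega^*$. The \emph{heights} of $q\in Q(\Omega)$ are the numbers
\[
V_q(\gamma)=\inf_{\gamma'\simeq\gamma}\int_{\gamma'}\abs{\re(\sqrt q\,dz)} .
\]
We call any such function $V=V_q$ a \emph{foliation}; it records the vertical measured foliation of $q$. By the Hubbard--Masur theorem, every foliation $V$ is realized on every marked domain $\Omega$ by exactly one differential $q_\Omega(V)$. Its \emph{extremal length} is $\Ext_\Omega(V)=\norm{q_\Omega(V)}$. We call $V$ \emph{tangential} if $q_\Omega(V)\le0$ on $\partial\Omega$, a property that does not depend on $\Omega$.

The Euclidean geometry of the target enters as follows. A \emph{density} is a continuous function $s\colon\Omega^*\to[0,1]$. It \emph{carries} $V$ if $\int_\gamma s\,\abs{dw}\ge V(\gamma)$ for every curve $\gamma$ in $\Omega^*$. Put
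\[
\A(s)=\int_{\Omega^*}\sqrt{1-s^2},\qquad \M(V)=\sup\{\A(s)\colon s\text{ carries }V\},
\]
with $\sup\emptyset=-\infty$. This is a concave problem with linear constraints. It is modeled on the maximal surface problem in Minkowski space \cite{BS}, with $s$ as the slope of a spacelike graph.

\begin{theorem}\label{dual}
For every marked domain $\Omega$,
\begin{equation}\label{formula}
\EE(\Omega)=\max_V\big\{2\M(V)+\Ext_\Omega(V)\big\},
\end{equation}
and the maximum is attained at exactly one foliation $V$. The Hopf differentials of every minimizing sequence converge in $L^1(\Omega)$ to $q=q_\Omega(V)$. A subsequence of the mappings converges, on a full subdomain $G$, to a harmonic diffeomorphism $h\colon G\to\Omega^*$ with
\[
\EE(\Omega)=\E[h]+\int_{\Omega\setminus G}\abs q .
\]
The least energy in Theorem~\ref{main} is the maximum of the same expression over tangential foliations.
\end{theorem}

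\begin{theorem}\label{unique}
A diffeomorphism $h\colon\Omega\to\Omega^*$ is energy-minimal if and only if $\Phi_h\in Q(\Omega)$. For $k\ge3$ each homotopy class contains at most one such diffeomorphism. Moreover, the foliation of $\Phi_h$ determines both $\Omega$ and $h$, up to a conformal change of variable.
\end{theorem}

We say that an energy-minimal diffeomorphism is \emph{in tension} if $\Phi_h\le0$ on $\partial\Omega$. Let $\Lip V$ be the least $\ell\in[0,\infty]$ such that $V(\gamma)\le\ell\abs\gamma$ for all curves in $\Omega^*$, where $\abs\gamma$ is the Euclidean length. A set is \emph{purely unrectifiable} if it meets every rectifiable arc in a set of zero length; the von Koch snowflake curve is an example.

\begin{theorem}\label{classify}
\begin{enumerate}[\rm(i)]
\item Assigning to $h$ the foliation of $\Phi_h$ gives a bijection from the energy-minimal diffeomorphisms onto $\Omega^*$ that are in tension, modulo conformal changes of variable, to the tangential foliations $V$ with $\Lip V<1$.
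\item The domains of these diffeomorphisms include a nonempty open subset of $\T$.
\item If $\partial\Omega^*$ is purely unrectifiable, then every energy-minimal diffeomorphism onto $\Omega^*$ is in tension, so the list in {\rm(i)} is complete. In this case $\Omega$ admits an energy-minimal diffeomorphism if and only if $G=\Omega$ in Theorem~\ref{main}.
\end{enumerate}
\end{theorem}

For example, take disjoint, noncontractible, pairwise nonhomotopic simple loops $\gamma_j$ in $\Omega^*$ and weights $H_j>0$. The weighted intersection number $\sum H_j\,i(\gamma,\gamma_j)$ is a tangential foliation \cite[\S21]{St}. It comes from an energy-minimal diffeomorphism exactly when it is at most $\ell\abs\gamma$ for some $\ell<1$ and all $\gamma$. For $k=2$, part (iii) says that $\Mod\Omega\le\Mod\Omega^*$ is necessary as well as sufficient when $\partial\Omega^*$ is purely unrectifiable.

Our last result is \cite[Conjecture 11.5]{IKKO}, with a proviso that cannot be omitted.

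\begin{theorem}\label{flat}
Let $\phi_\epsilon(x+iy)=\epsilon x+iy$, and suppose that some bounded component of $\C\setminus\Omega^*$ is not a horizontal segment. If $\epsilon>0$ is small enough, then no homotopy class of homeomorphisms of $\Omega$ onto $\phi_\epsilon(\Omega^*)$ contains an energy-minimal one.
\end{theorem}

Indeed, if $\Omega^*$ is a rectangle with sides parallel to the axes, minus a horizontal segment, then $\Mod\phi_\epsilon(\Omega^*)\ge\Mod\Omega^*$ for $\epsilon<1$. Minimizers then exist for all such $\epsilon$ whenever $\Mod\Omega\le\Mod\Omega^*$.

\section{Basic properties of foliations}\label{foliations}

Elements of $Q(\Omega)$ extend by reflection to the double of $\Omega$, a closed surface of genus $k-1$. The height of a crosscut is half the height of its double. The following classical facts are read off from the double.

\begin{enumerate}[(F1)]
\item The integral of $\abs{\re(\sqrt q\,dz)}$ equals the height for each of the following paths: a boundary circle; a noncritical horizontal crosscut; a loop formed by a horizontal arc and a short vertical segment, where the arc leaves from one side of the segment and returns to the other. Each height depends continuously on $q$. See \cite[\S24]{St}.
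\item The differential $q_\Omega(V)$ exists, is unique, and depends continuously on $\Omega\in\T$ and on $V$. For any two marked domains this gives a homeomorphism $Q(\Omega)\to Q(\Omega')$ preserving heights \cite{HM,Ke,Gb}.
\item Let $\psi_\nu\colon\Omega\to\Omega_\nu$ be quasiconformal with Beltrami coefficient $\nu$. The map $\nu\mapsto\Omega_\nu\in\T$ is a $C^1$ submersion. At $\nu=0$ the covectors of $\T$ are the functionals $\nu\mapsto\re\int\nu q$ with $q\in Q(\Omega)$ \cite{Gb}. Gardiner's formula \cite{Ga} states that
\[
\Ext_{\Omega_\nu}(V)=\Ext_\Omega(V)-2\re\int_\Omega\nu\,q_\Omega(V)+o(\norm\nu_\infty).
\]
\end{enumerate}

By (F1), $q\le0$ on $\partial\Omega$ exactly when the boundary loops have height zero. So tangency depends only on $V$. Let $u$ be harmonic in $\Omega$, equal to $1$ on one boundary circle and to $0$ on the others. Hopf's lemma gives $u_z^2<0$ on $\partial\Omega$. Hence $\{q<0\text{ on }\partial\Omega\}$ is nonempty and is the interior of $\{q\le0\text{ on }\partial\Omega\}$. By (F2), the strict inequality also depends only on $V$.

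A change of variables gives
\begin{equation}\label{variation}
\E[h\circ\psi_\nu^{-1}]=\int\frac{(1+\abs\nu^2)\abs{Dh}^2-2\re(\nu\Phi_h)}{1-\abs\nu^2}
=\E[h]-2\re\int\nu\Phi_h+O(\norm\nu_\infty^2).
\end{equation}

\begin{lemma}\label{weyl}
Let $\Phi\in L^1(\Omega)$. If $\re\int\Phi\,\xi_{\bar z}=0$ for all smooth vector fields $\xi$ on $\overline\Omega$ tangent to $\partial\Omega$, then $\Phi\in Q(\Omega)$. If also $\re\int\Phi\,\xi_{\bar z}\le0$ for all fields that nowhere point outward on $\partial\Omega$, then $\Phi\le0$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
Extend $\Phi\,dz^2$ symmetrically to the double. Every smooth field on the double is $\xi+i\xi'$ with $\xi,\xi'$ symmetric, and symmetric fields are tangent to $\partial\Omega$. So the extension is weakly holomorphic, and Weyl's lemma applies. Now let $\tau$ be the positive unit tangent, and take $\xi=ia\tau$ on $\partial\Omega$ with $a\ge0$. Stokes' theorem gives $\int_\Omega\Phi\,\xi_{\bar z}=\frac12\int_{\partial\Omega}a\,\Phi\tau^2\,\abs{dz}$, and the sign follows.
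\end{proof}

A \emph{core} of a domain is a compact, smoothly bounded, connected subset whose complement in the domain consists of $k$ rings, the \emph{collars}. A core of a full subdomain of $\Omega$ is also a core of $\Omega$.

Given $q$, let $e$ be a unit vector with $qe^2=\abs q$, taking $e=1$ where $q=0$. For a mapping $g$ put $g_\hh=Dg\,e$ and $g_\vv=Dg\,(ie)$. Then
\begin{equation}\label{frame}
\Phi_g\,e^2=\abs{g_\hh}^2-\abs{g_\vv}^2-2i\langle g_\hh,g_\vv\rangle .
\end{equation}
A continuous field $n$ of seminorms on a marked domain \emph{carries} $V$ if $\int_\gamma n(\dot\gamma)\ge V(\gamma)$ for all curves. A subdomain $G\subset\Omega$ is \emph{admissible for $V$} if either $G=\Omega$, or $G$ is full and $V$ is tangential. The next lemma is a version of the minimal norm property \cite{Ga,MS} that allows such subdomains.

\begin{lemma}\label{lengtharea}
Let $q=q_\Omega(V)$ and let $G$ be admissible for $V$. Let $g\colon G\to Y$ be a homeomorphism of class $W^{1,2}_{\rm loc}$ that respects the markings, and let $n$ carry $V$ on $Y$. Then
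\[
\int_G n(g_\hh)\abs q^{1/2}\ge\norm q,\qquad\text{and hence}\qquad\int_G n(g_\hh)^2\ge\norm q .
\]
\end{lemma}

\begin{proof}
Assume $q\ne0$. If $\gamma$ is a curve in $\Omega$ and $\gamma_j$ are the components of its part in $G$, then
\begin{equation}\label{subadd}
V(\gamma)\le\sum_jV(\gamma_j).
\end{equation}
This needs proof only if $G\ne\Omega$. Take a core $K$ of $G$, push the collars onto $\partial K$, and identify $K$ with $\overline\Omega$. Then $\gamma$ becomes a concatenation of boundary paths and of the finitely many $\gamma_j$ that meet $K$. The form $\re(\sqrt q\,dz)$ vanishes along $\partial\Omega$. So we may replace each $\gamma_j$ by any crosscut in its class and reconnect the pieces along the boundary at no cost. This proves \eqref{subadd}.

Put $F=n(g_\hh)\abs q^{-1/2}$ on $G$ and $F=0$ elsewhere. We must show that $\int F\abs q\ge\int\abs q$, and may assume that the left side is finite. Run along the horizontal trajectories with unit speed in the metric $\abs q^{1/2}\abs{dz}$. On almost every trajectory $g$ is locally absolutely continuous where defined, and $F$ is the $n$-speed of the image. The area $\norm q$ is finite. Hence, up to a null set, $\Omega$ is the union of a set $A$ swept by noncritical horizontal crosscuts and a set $B$ swept by trajectories that can be followed forever in both directions.

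On almost every crosscut $\gamma\subset A$, we have $\int_\gamma F\ge\sum V(\gamma_j)\ge V(\gamma)$. By (F1), $V(\gamma)$ is the length of $\gamma$. Integrating across the trajectories gives $\int_AF\abs q\ge\int_A\abs q$.

On $B$, doubled by the choice of a direction, the horizontal flow preserves a finite measure. By Birkhoff's theorem the time averages of $F$ converge almost everywhere to an invariant function $F^*$ with the same integral as $F$. By Poincar\'e recurrence, the trajectory from almost every $z\in B$ returns, at times $T_m\to\infty$ and with its initial direction, to points tending to $z$ on the vertical segment through $z$. Closing up along this segment gives loops of height $T_m$, by (F1).

If $z\in G$, the image of the closing segment can be replaced by a straight segment of length $o(1)$. Then \eqref{subadd} gives $\int_0^{T_m}F\ge T_m-o(1)$, so $F^*(z)\ge1$. By invariance, $F^*\ge1$ on almost every trajectory in $B$ that meets $G$. If a recurrent trajectory missed $G$, the loops would lie in a collar and have height zero, which they do not. Thus $\int_BF\abs q\ge\int_B\abs q$. The second assertion follows by the Cauchy--Schwarz inequality.
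\end{proof}

Taking $g$ to be the identity and $n=\abs{\re(\sqrt{q_G(V)}\,dz)}$, we recover the known monotonicity (see \cite{KPT})
\begin{equation}\label{monotone}
\Ext_G(V)\ge\Ext_\Omega(V)\qquad\text{for $G$ full and $V$ tangential.}
\end{equation}

\section{The energy inequality and uniqueness}\label{inequality}

\begin{proposition}\label{defect}
Let the density $s$ carry $V$, let $q=q_\Omega(V)$, and let $G$ be admissible for $V$. For a homeomorphism $g\colon G\to\Omega^*$ put
\[
\Delta=\E[g]-2\A(s)-\Ext_\Omega(V).
\]
Write $a=\abs{g_\hh}$, $b=\abs{g_\vv}$, $p=\abs q^{1/2}$, $\sigma=s\circ g$ and $t=\sqrt{1-\sigma^2}$. Then
\begin{equation}\label{remainder}
\Delta\ge\int_G\big[(\sigma a-p)^2+(ta-b)^2+2t(ab-J_g)\big]+\int_{\Omega\setminus G}\abs q\ \ge0 .
\end{equation}
If $\Phi_g$ is extended by zero outside $G$, then, with an absolute constant $C$,
\begin{equation}\label{stable}
\norm{\Phi_g-q}_{L^1(\Omega)}\le C\,\E[g]^{3/4}\Delta^{1/4}.
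\end{equation}
\end{proposition}

\begin{proof}
We have $0\le J_g\le ab$ and the identity
\[
a^2+b^2=(\sigma a-p)^2+(ta-b)^2+2t(ab-J_g)+2tJ_g+2\sigma ap-p^2 .
\]
The change of variables formula holds for $W^{1,2}$ homeomorphisms, so $\int_GtJ_g=\A(s)$. By Lemma~\ref{lengtharea}, $\int_G(2\sigma ap-p^2)\ge\norm q+\int_{\Omega\setminus G}\abs q$. This proves \eqref{remainder}.

For \eqref{stable} we use \eqref{frame} and the estimates
\begin{align*}
\abs{a^2-b^2-p^2}&\le\abs{\sigma a-p}(a+p)+\abs{ta-b}(a+b),\\
\langle g_\hh,g_\vv\rangle^2\le2ab(ab-J_g)&\le2a^2\big[t(ab-J_g)+b\abs{ta-b}\big].
\end{align*}
Since $\norm q\le\E[g]$ and $\Delta\le\E[g]$, the claim follows from \eqref{remainder} and the Cauchy--Schwarz inequality.
\end{proof}

Let $G\subset\Omega$ be full. We say that a diffeomorphism $h\colon G\to\Omega^*$ is \emph{calibrated} by $q\in Q(\Omega)$ if $\Phi_h=q$ on $G$ and one of the following holds: $G=\Omega$; or $q\le0$ on $\partial\Omega$ and $\Omega\setminus G$ is a finite union of vertical segments. For such $h$, let $n_h$ be the field on $\Omega^*$ obtained by transporting $\abs{\re(\sqrt q\,dz)}$, and let $s_h$ be its norm. By \eqref{frame}, $h_\hh\perp h_\vv$ and $\abs{h_\hh}^2-\abs{h_\vv}^2=\abs q$. Hence
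\begin{equation}\label{slope}
s_h\circ h=\frac{\abs q^{1/2}}{\abs{h_z}+\abs{h_{\bar z}}}<1,\qquad
\abs{Dh}^2=\abs q+2\sqrt{1-(s_h\circ h)^2}\,J_h .
\end{equation}

\begin{lemma}\label{rigid}
Let $h$ be calibrated by $q$, and let $V=V_q$. Then $s_h$ carries $V$, $\A(s_h)=\M(V)$, and
\[
\E[h]=2\M(V)+\Ext_\Omega(V).
\]
If $\Omega'$ is any marked domain, $G'\subset\Omega'$ is admissible for $V$, and a homeomorphism $g\colon G'\to\Omega^*$ satisfies $\E[g]\le2\M(V)+\Ext_{\Omega'}(V)$, then $h^{-1}\circ g$ is conformal.
\end{lemma}

\begin{proof}
A crosscut of $G$ can be prolonged to $\partial\Omega$ along the vertical slits, if there are any, at no cost in height. So $n_h$ carries $V$, and so does $s_h$. Integrating \eqref{slope} gives $\E[h]=2\A(s_h)+\norm q$. By Proposition~\ref{defect}, no density carrying $V$ can have a larger value of $\A$.

For $g$, use the notation of Proposition~\ref{defect} on $\Omega'$ with $s=s_h$. Then $\Delta=0$ and $t>0$, so almost everywhere $\sigma a=p$, $b=ta$ and $g_\hh\perp g_\vv$. If $V=0$, this says that $g$ is conformal, and so is $h$. Otherwise $n_h(g_\hh)\le\sigma a=p$, and Lemma~\ref{lengtharea} forces equality almost everywhere. Thus $g_\hh$ points in the direction where the rank one seminorm $n_h$ is largest, and $n_h(g_\vv)=0$. In the Riemannian metric $\abs{dw}^2-n_h^2$, the vectors $g_\hh$ and $g_\vv$ are therefore orthogonal and both have length $b$. The same holds for $h$. So $h^{-1}\circ g$ is a $W^{1,2}_{\rm loc}$ solution of the Cauchy--Riemann equations.
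\end{proof}

\begin{proof}[Proof of Theorem~\ref{unique}]
If $h$ is energy-minimal, apply \eqref{variation} to the flow of a field $\xi$ tangent to $\partial\Omega$. The flow has Beltrami coefficient $t\xi_{\bar z}+O(t^2)$ at time $t$, so Lemma~\ref{weyl} gives $\Phi_h\in Q(\Omega)$. Conversely, if $\Phi_h\in Q(\Omega)$, then $h$ is calibrated, and it is energy-minimal by Lemma~\ref{rigid} and Proposition~\ref{defect}.

The last part of Lemma~\ref{rigid} applies to any other energy-minimal diffeomorphism that has the same marked domain or the same foliation. For $k\ge3$, a conformal automorphism homotopic to the identity is the identity.
\end{proof}

\section{Compactness and harmonic replacement}\label{compactness}

\begin{lemma}\label{proper}
The function $\EE$ is continuous on $\T$, and its sublevel sets are compact.
\end{lemma}

\begin{proof}
A $K$-quasiconformal change of variable alters the energy by a factor of at most $K$, which gives continuity. Let $g\colon\Omega\to\Omega^*$ have energy at most $M$.

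Given a noncontractible simple loop in $\Omega^*$, fix a smooth ring $R\Subset\Omega^*$ around it and a Lipschitz function $u$ equal to $0$ and $1$ on the two sides of $R$. Testing with $u\circ g$ shows that the capacity of $g^{-1}(R)$ is at most $CM$. By the Schwarz lemma, the corresponding hyperbolic geodesic in $\Omega$ has length at most $C'M$. The constants depend only on the loop and on $\Omega^*$.

Next let $d>0$ be the least diameter of a hole of $\Omega^*$. In a ring of $\Omega$ parallel to a boundary component, every separating loop has an image of length at least $d$. So the modulus of the ring is at most $2\pi M/d^2$. By the collar lemma, the peripheral geodesics of $\Omega$ have lengths bounded below.

These upper bounds, for finitely many loops, together with the lower bounds confine the Fenchel--Nielsen coordinates of $\Omega$ to a compact set.
\end{proof}

We need the following result from \cite[\S3]{IKKO}. A sequence of homeomorphisms of $\Omega$ onto $\Omega^*$ with bounded energy has a subsequence that converges, locally uniformly and weakly in $W^{1,2}$, to a mapping $h\colon\Omega\to\overline{\Omega^*}$. Moreover $h(\Omega)\supset\Omega^*$, and the preimage of every connected subset of $\Omega^*$ is connected. The next argument adapts the harmonic replacement of \cite[\S4]{IKKO} to sequences.

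\begin{proposition}\label{limit}
Every minimizing sequence $g_m$ for $\EE(\Omega)$ has a subsequence that converges, on a full subdomain $G$, to a harmonic diffeomorphism $h\colon G\to\Omega^*$ in the given class. The convergence is locally uniform and strong in $W^{1,2}_{\rm loc}(G)$, and $\E[h]\le\EE(\Omega)$. In particular, an energy-minimal homeomorphism is a harmonic diffeomorphism.
\end{proposition}

\begin{proof}
Let $h$ be the limit just described, and put $G=h^{-1}(\Omega^*)$. Fix a disk $D\Subset\Omega^*$. Let $\tilde g_m$ equal $g_m$ outside the Jordan domain $g_m^{-1}(D)$ and be harmonic inside it. By the Rad\'o--Kneser--Choquet theorem, $\tilde g_m$ is a homeomorphism, and it lies in the same class. By Dirichlet's principle,
\[
\E[g_m-\tilde g_m]=\E[g_m]-\E[\tilde g_m]\le\E[g_m]-\EE(\Omega)\to0 .
\]
Every compact subset of the domain $U=h^{-1}(D)$ lies in $g_m^{-1}(D)$ for large $m$. Hence $h$ is harmonic in $U$, $\tilde g_m\to h$ smoothly there, and $g_m\to h$ in $W^{1,2}_{\rm loc}(U)$.

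Since $h(U)=D$, the Jacobian of $h$ is not identically zero in $U$. Hurwitz's theorem then gives $h_z\ne0$, and the maximum principle gives $\abs{h_{\bar z}/h_z}<1$. So $h$ is a local diffeomorphism on $G$. Its fibers are connected, so it is injective. Now $g_m^{-1}\to h^{-1}$ locally uniformly, and these maps into $\Omega$ are homotopic for large $m$. Thus $G$ is full and $h$ is in the given class. The energy bound is lower semicontinuity.
\end{proof}

\section{Existence: Theorem~\ref{main}}\label{existence}

\subsection*{The minimizer}
Let $E_0$ be the infimum of $\EE(G)$ over full subdomains, and let $\EE(G_m)\to E_0$. By Lemma~\ref{proper} we may assume that $G_m\to\Omega'$ in $\T$, and then $\EE(\Omega')=E_0$. There are quasiconformal maps $\psi_m\colon\Omega'\to G_m$ that respect the markings and have dilatations tending to $1$. They send a fixed noncontractible loop to noncontractible loops of $\Omega$, whose diameters are bounded below. So a subsequence converges to a conformal embedding of $\Omega'$ in $\Omega$, homotopic to $\psi_m$ for large $m$.

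We may therefore regard $\Omega'$ as a full subdomain of $\Omega$. Proposition~\ref{limit}, applied to $\Omega'$, gives a harmonic diffeomorphism $h\colon G\to\Omega^*$ with $\E[h]=E_0$. The same argument works if the homotopy class is allowed to vary with $m$.

\subsection*{The slits}
Extend $\Phi_h$ by zero to a function $q\in L^1(\Omega)$. Let $\xi$ be a smooth field that nowhere points outward on $\partial\Omega$, and let $\psi_t$ be its flow. For $t\ge0$ the domain $\psi_t(G)$ is full in $\Omega$, so $h\circ\psi_t^{-1}$ is a competitor. By \eqref{variation}, $\re\int q\,\xi_{\bar z}\le0$. Lemma~\ref{weyl} shows that $q\in Q(\Omega)$ and $q\le0$ on $\partial\Omega$. If $q=0$, then $h$ is conformal. Assume $q\ne0$. Since $q$ vanishes almost everywhere on $\Omega\setminus G$, this set has measure zero.

Let $\Psi\colon G_0\to G$ be conformal, with $G_0$ bounded by circles. The map $h\circ\Psi$ is also minimal among full subdomains of $G_0$. So the same argument shows that $q_0=(q\circ\Psi)\Psi'^2$ lies in $Q(G_0)$ and that $q_0\le0$ on $\partial G_0$.

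The map $\Psi$ preserves lengths of paths in the flat metrics of $q_0$ and $q$. Hence it extends continuously to $\overline{G_0}$. It sends vertical arcs to vertical arcs, and by passing to the limit it sends each circle of $\partial G_0$ to a vertical path of finite length. Thus $\partial G$ is a finite union of vertical segments. The set $\Omega\setminus G$ has no interior, so it is such a union too. Since $G$ is connected and full, these segments form trees attached to $\partial\Omega$.

At a free end of a slit the interior angle of $G$ in the flat metric is at least $2\pi$. The corresponding point of $\partial G_0$ is then a zero of $q_0$ of order at least two. On the double, $q_0$ has $4k-8$ zeros. So there are at most $2k-4$ free ends.

A vertical segment can leave the vertical curve $\partial\Omega$ only at a zero of $q$. We record the consequence:
\begin{equation}\label{noslits}
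\text{if $q<0$ on $\partial\Omega$, then $G=\Omega$.}
\end{equation}

\subsection*{Uniqueness}
If $h$ is conformal, then $E_0=2\abs{\Omega^*}$ and all minimizers are conformal. Otherwise $h$ is calibrated by $q$, and $V=V_q$ is tangential. Lemma~\ref{rigid} gives $E_0=2\M(V)+\Ext_\Omega(V)$ and shows that every minimizer differs from $h$ by a conformal change of variable. This proves Theorem~\ref{main}.

The formula for $E_0$ also holds in the conformal case, with $V=0$. By Proposition~\ref{defect}, no tangential foliation gives a larger value. This proves the last assertion of Theorem~\ref{dual}. \qed

\section{Classification: Theorem~\ref{classify}}\label{classification}

\begin{proof}[Proof of {\rm(i)}]
Injectivity is part of Theorem~\ref{unique}. Let $h$ be in tension, with $q=\Phi_h$ and $V=V_q$. Take a core $K$ of $\Omega^*$ and a locally Lipschitz map $r\colon\Omega^*\to\overline\Omega$, homotopic to $h^{-1}$, that maps $K$ diffeomorphically onto $\overline\Omega$ and the collars into $\partial\Omega$. Since $\re(\sqrt q\,dz)$ vanishes along $\partial\Omega$, integrating it over $r\circ\gamma$ gives $V(\gamma)\le C\abs{\gamma\cap K}$ for every curve $\gamma$ in $\Omega^*$. Also $s_h\le1-\eta$ on $K$ for some $\eta>0$. Hence
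\[
V(\gamma)\le\int_\gamma s_h\le\abs\gamma-\eta\abs{\gamma\cap K}\le\abs\gamma-\frac\eta C\,V(\gamma),
\]
and $\Lip V<1$.

Conversely, let $V$ be tangential with $\ell=\Lip V<1$. The constant density $\ell$ carries $V$, so Lemma~\ref{lengtharea} gives $\Ext_\Omega(V)\le\ell^2\EE(\Omega)$ for every marked domain. Thus the continuous function
\[
P(\Omega)=\EE(\Omega)-\Ext_\Omega(V)\ge(1-\ell^2)\EE(\Omega)
\]
attains its minimum on $\T$, by Lemma~\ref{proper}. Let $\Omega$ be a minimum point, and let $h\colon G\to\Omega^*$ be given by Proposition~\ref{limit}. By \eqref{monotone},
\[
\E[h]-\Ext_G(V)\le P(\Omega)=\min P .
\]
So the pair $(G,h)$ minimizes $\E[g]-\Ext_{G'}(V)$ among all marked domains $G'$ and all homeomorphisms $g\colon G'\to\Omega^*$. In particular $h$ is energy-minimal on $G$. Vary the pair by an arbitrary Beltrami coefficient $\nu$ on $G$. Formula \eqref{variation} and Gardiner's formula give $\re\int_G\nu\,(\Phi_h-q_G(V))=0$. Hence $\Phi_h=q_G(V)$.
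\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Let $\mathcal U\subset\T$ consist of the domains that admit an energy-minimal diffeomorphism whose Hopf differential is strictly negative on the boundary. By \S\ref{foliations} there is a foliation $V$ whose differentials are strictly negative on the boundary. The estimate $V(\gamma)\le C\abs{\gamma\cap K}$ above holds for every tangential foliation, so $\Lip V<\infty$. Applying (i) to a small multiple of $V$ shows that $\mathcal U$ is nonempty.

Let $\Omega_0\in\mathcal U$, with diffeomorphism $h_0$ and foliation $V_0$, and let $\Omega_m\to\Omega_0$ in $\T$. We represent these by converging domains bounded by circles. Let $h_m\colon G_m\to\Omega^*$ and $q_m\in Q(\Omega_m)$ be as in \S\ref{existence}. Apply Proposition~\ref{defect} to $h_m$, with $s_{h_0}$ and $V_0$. We get
\[
\Delta\le\EE(\Omega_m)-\EE(\Omega_0)+\Ext_{\Omega_0}(V_0)-\Ext_{\Omega_m}(V_0)\to0 .
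\]
So $\norm{q_m-q_{\Omega_m}(V_0)}\to0$ by \eqref{stable}. By (F2) and reflection, $q_m\to\Phi_{h_0}$ uniformly up to the boundary. Thus $q_m<0$ on $\partial\Omega_m$ for large $m$, and $G_m=\Omega_m$ by \eqref{noslits}. Hence $\mathcal U$ is open.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
Suppose that $h$ is energy-minimal and $\Phi_h>0$ on an arc of $\partial\Omega$. In a suitable conformal coordinate $z=x+iy$, the arc is a real interval $I$, the domain lies above it, and $\Phi_h=1$. Then $\omega=2\overline{h_{\bar z}}=1/(2h_z)$ is holomorphic with $0<\abs\omega<1$, and $\abs{h_x}^2=\abs{h_y}^2+1$.

The function $\omega$ has nonzero nontangential limits almost everywhere on $I$. By Egorov's theorem there are a compact set $A\subset I$ of positive length, on which these limits exist, and a number $y_0>0$ such that $Dh$ is bounded on the set $\dist(x,A)<y<y_0$. Shrinking $A$, we may assume that its diameter is less than $y_0/2$. On the convex hull of $A$, the paths
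\[
\beta_t(x)=h\big(x+i\dist(x,A)+it\big),\qquad 0<t<y_0/2,
\]
are uniformly Lipschitz, and they converge uniformly to a Lipschitz path $\beta$ as $t\to0$. Almost everywhere on $A$, the derivative $\beta_t'(x)=h_x(x+it)$ converges to a limit of modulus at least $1$. So $\abs{\beta'}\ge1$ almost everywhere on $A$. By the area formula, $\beta(A)$ has positive length. But $\beta(A)\subset\partial\Omega^*$, which contradicts pure unrectifiability. Hence $h$ is in tension.

If $G=\Omega$ in Theorem~\ref{main}, the minimizer there is energy-minimal on $\Omega$. Conversely, an energy-minimal diffeomorphism of $\Omega$ is in tension. By Lemma~\ref{rigid} and Proposition~\ref{defect}, it is then minimal among all full subdomains. By uniqueness, $G$ and $\Omega$ are conformally equivalent as marked domains. The inclusion of a proper subdomain strictly shortens closed hyperbolic geodesics, so $G=\Omega$.
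\end{proof}

\section{Duality: Theorem~\ref{dual}}\label{duality}

Proposition~\ref{defect} gives the inequality $\ge$ in \eqref{formula}. To prove the reverse inequality, fix a $K_0$-quasiconformal map $g_0\colon\Omega\to\Omega^*$ in the class, and let $L>K_0$. The $L$-quasiconformal maps in the class form a compact family, as one sees on the doubles of the circular models. Let $h_L$ be one of least energy among them, and put $f_L=h_L^{-1}$.

\subsection*{Step 1: a Lagrange multiplier}
This is a variant of the Hamilton--Krushkal argument for extremal quasiconformal maps. Write $h=h_L$, $\Phi=\Phi_h$ and $\mu=h_{\bar z}/h_z$, and let $\kappa=(1+\abs\mu)/(1-\abs\mu)\le L$. The map $h\circ\psi_\nu^{-1}$ is $L$-quasiconformal exactly when $\nu(z)\in D_z$ almost everywhere, where $D_z$ is the closed hyperbolic disk with center $\mu(z)$ and radius $\log L$. These $\nu$ form a convex set $\mathcal C\subset L^\infty(\Omega)$ that contains $0$ and has nonempty interior.

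Let $\pi(\nu)=\Omega_\nu\in\T$. No interior point $\nu$ of $\mathcal C$ satisfies both $d\pi_0(\nu)=0$ and $\re\int\nu\Phi>0$. Otherwise the implicit function theorem would give a path $t\nu+o(t)$ in the fiber of $\pi$ through $0$. For small $t>0$ it would lie in $\mathcal C$ and, by \eqref{variation}, lower the energy. Hence the finite-dimensional convex set
\[
\Big\{\Big(r-\re\int\nu\Phi,\ d\pi_0(\nu)\Big)\colon r>0,\ \nu\in\operatorname{int}\mathcal C\Big\}
\]
misses the origin. Separating it from the origin and using (F3), we find $\lambda\ge0$ and $q_L\in Q(\Omega)$, not both zero, such that
\[
\re\int\nu\,(q_L-\lambda\Phi)\ge0\qquad\text{for all }\nu\in\mathcal C .
\]
The constraint defining $\mathcal C$ is pointwise. So for almost every $z$ the integrand is nonnegative for all $\nu\in D_z$. Where $\kappa<L$, the origin is interior to $D_z$, and $q_L=\lambda\Phi$. Where $\kappa=L$, the origin lies on $\partial D_z$ with inner normal $\mu$, and $q_L-\lambda\Phi$ is a nonnegative multiple of $\bar\mu$. Since $\Phi=4\abs{h_z}^2\bar\mu$, we conclude that
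\[
q_L=\theta\,\Phi,\qquad\theta\ge\lambda,\qquad\theta=\lambda\ \text{ where }\kappa<L .
\]

\subsection*{Step 2: estimates}
Put $s_L=\abs{q_L}^{1/2}/(\abs{h_z}+\abs{h_{\bar z}})$. Regard $s_L$, $\kappa$ and $\theta$ as functions on $\Omega^*$ by means of $h$, and let $B_L\subset\Omega^*$ be the set where $\kappa=L$. The horizontal direction of $q_L$ is the direction of greatest stretching of $h$. Therefore
\begin{equation}\label{pointwise}
\big|\re\big((\sqrt{q_L}\circ f_L)\,Df_L\,\xi\big)\big|\le s_L\abs\xi\qquad\text{for all $\xi$, almost everywhere.}
\end{equation}
Direct computation gives
\[
s_L^2=\theta(1-\kappa^{-2}),\qquad\norm{q_L}=\int_{\Omega^*}\kappa s_L^2,\qquad\E[h]=\int_{\Omega^*}(\kappa+\kappa^{-1}).
\]
Apply Lemma~\ref{lengtharea} to $f_L\circ g_0\colon\Omega\to\Omega$ with $n=\abs{\re(\sqrt{q_L}\,dz)}$. By \eqref{pointwise},
\begin{equation}\label{apriori}
\int_{\Omega^*}\kappa s_L^2=\norm{q_L}\le K_0\int_{\Omega^*}s_L^2 .
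\end{equation}
If $\lambda=0$, then $q_L\ne0$ and $s_L=0$ off $B_L$, so \eqref{apriori} contradicts $L>K_0$. We may thus take $\lambda=1$. Then $s_L<1$ off $B_L$, and \eqref{apriori} yields
\begin{equation}\label{small}
\int_{B_L}s_L^2\le\frac{K_0\abs{\Omega^*}}{L-K_0},\qquad\norm{q_L}\le\frac{K_0L\abs{\Omega^*}}{L-K_0}.
\end{equation}
The function $\kappa+\kappa^{-1}-\kappa s_L^2$ equals $2\sqrt{1-s_L^2}$ off $B_L$ and is at most $2/L$ on $B_L$. Hence
\[
\EE(\Omega)\le\E[h_L]\le2\A(\min(s_L,1))+\frac{2\abs{\Omega^*}}L+\norm{q_L}.
\]
Let $L\to\infty$ along a sequence such that $q_L\to q$ in $Q(\Omega)$ and $s_L\to s$ weakly in $L^2(\Omega^*)$. By \eqref{small}, $\min(s_L,1)$ has the same weak limit, so $0\le s\le1$. The functional $\A$ is concave, hence weakly upper semicontinuous, and
\begin{equation}\label{upper}
\EE(\Omega)\le2\A(s)+\norm q .
\end{equation}

\subsection*{Step 3: the constraints pass to the limit}
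Let $V=V_q$, $d(w)=\dist(w,\partial\Omega^*)$ and $0<\epsilon<1/2$. Let $s^\epsilon(w)$ be the mean of $s$ over the disk with center $w$ and radius $\epsilon d(w)$, and define $s_L^\epsilon$ in the same way. Then $s^\epsilon$ is a density, and $s_L^\epsilon\to s^\epsilon$ pointwise and locally boundedly. We claim that
\begin{equation}\label{carry}
s^\epsilon\text{ carries }V/(1+\epsilon).
\end{equation}

For $a\in\DD$ let $T_a(w)=w+\epsilon d(w)a$. This map preserves the classes of curves and increases lengths by a factor of at most $1+\epsilon$. If $\gamma$ is a compact rectifiable path, then for almost every $a$ the map $f_L$ is absolutely continuous on $T_a\gamma$ and obeys the chain rule there. This follows from Fuglede's lemma and Fubini's theorem. For a loop $\gamma$, \eqref{pointwise} therefore gives
\[
V_{q_L}(\gamma)\le(1+\epsilon)\int_\gamma s_L\circ T_a\qquad\text{for almost every }a .
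\]
Average over $a$ and let $L\to\infty$. By the continuity of heights, $V(\gamma)\le(1+\epsilon)\int_\gamma s^\epsilon$.

Now let $\gamma$ be a crosscut. Take $\delta>0$ so small that the set $\{d<2\delta\}$ misses a core, all boundary components have diameter greater than $4\delta$, and $\gamma$ has a point with $d>6\delta$. Choose a compact subarc $\gamma'$ through that point so that the rest of $\gamma$ lies in $\{d<\delta/4\}$ and the endpoints of $\gamma'$ are within $\delta/4$ of points $b_1,b_2\in\partial\Omega^*$. For $\delta<r<2\delta$, the circle $\abs{w-b_j}=r$ meets both $T_a\gamma'$ and $\partial\Omega^*$. Since $s\le1$, the integral of $s_L$ over $\{w\in\Omega^*\colon\abs{w-b_j}<2\delta\}$ is at most $4\pi\delta^2+o(1)$ as $L\to\infty$. So we can choose a radius $r=r(L,j)$ such that $f_L$ is locally absolutely continuous on the part of the circle in $\Omega^*$, obeys the chain rule there, and $s_L$ has integral at most $4\pi\delta+o(1)$ over it.

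Cut each end of $T_a\gamma'$ where it first meets the corresponding circle, and continue along the circle to $\partial\Omega^*$. These changes take place in the collars, so the new crosscut is homotopic to $\gamma$. Thus
\[
V_{q_L}(\gamma)\le(1+\epsilon)\int_{\gamma'}s_L\circ T_a+8\pi\delta+o(1),
\]
where $o(1)$ does not depend on $a$. Average over $a$, let $L\to\infty$, and then let $\delta\to0$. This proves \eqref{carry}.

\subsection*{Step 4: conclusion}
As $\epsilon\to0$, we have $s^\epsilon\to s$ almost everywhere. Proposition~\ref{defect}, \eqref{carry} and \eqref{upper} now give $\EE(\Omega)=2\A(s)+\norm q$.

Let $g_m$ be any minimizing sequence. Its defect $\Delta$ with respect to $s^\epsilon$ and $V/(1+\epsilon)$ tends to zero when first $m\to\infty$ and then $\epsilon\to0$. By \eqref{stable}, $\Phi_{g_m}\to q$ in $L^1(\Omega)$. Let $h\colon G\to\Omega^*$ be given by Proposition~\ref{limit}. Then $\Phi_h=q$ on $G$. Passing to the same limits in the first term of \eqref{remainder}, on compact subsets of $G$, gives
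\[
s\circ h=\frac{\abs q^{1/2}}{\abs{h_z}+\abs{h_{\bar z}}}\qquad\text{almost everywhere in }G .
\]
So $s$ may be taken continuous, and $s^\epsilon\to s$ locally uniformly. As in \eqref{slope}, $\E[h]=2\A(s)+\int_G\abs q$, which is the asserted energy identity.

Finally, $s$ carries $V$. For loops, let $\epsilon\to0$ in \eqref{carry}. For a crosscut, first replace its ends by arbitrarily short straight segments to $\partial\Omega^*$, on which $s^\epsilon\le1$, and then let $\epsilon\to0$. Hence $\A(s)\le\M(V)$, and the maximum in \eqref{formula} is attained at $V$. If it is also attained at $V'$, then \eqref{stable} gives $\Phi_{g_m}\to q_\Omega(V')$, so $V'=V$. The last assertion of the theorem was proved in \S\ref{existence}. \qed

\section{Nonexistence: Theorems~\ref{counter} and~\ref{flat}}\label{nonexistence}

\begin{proof}[Proof of Theorem~\ref{counter}]
Fix $0<r<1$ and distinct points $p_1,\dots,p_{k-1}$ in $r\DD$. For small $\epsilon>0$ let
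\[
\Omega_\epsilon=r\DD\setminus\bigcup_j\{\abs{z-p_j}\le2\epsilon\},\qquad
\Omega^*_\epsilon=\DD\setminus\bigcup_j\{\abs{w-p_j}\le\epsilon\}.
\]
Radial stretchings near the boundary circles give maps $\Omega_\epsilon\to\Omega_\epsilon^*$, in the class of the inclusion, whose dilatations and energies are bounded independently of $\epsilon$. Suppose that minimizers $h_\epsilon$ exist, in either sense, for a sequence $\epsilon\to0$. They have bounded energy, they are harmonic diffeomorphisms by Proposition~\ref{limit}, and $\Phi_{h_\epsilon}\in Q(\Omega_\epsilon)$. A subsequence converges on $r\DD\setminus\{p_j\}$ to a bounded harmonic map $h$, which extends harmonically to $r\DD$.

Let $\delta$ be small and $2\epsilon<\delta^2$. By the Courant--Lebesgue lemma, some circle about $p_j$ with radius in $(\delta^2,\delta)$ has an image of length at most $C(\log1/\delta)^{-1/2}$. The image separates one boundary component of $\Omega_\epsilon^*$ from all the others. It is too short to surround two holes, so it surrounds exactly one. Here we use $k\ge3$. It follows that $h_\epsilon$ takes the outer boundary to the outer boundary. Letting $\epsilon\to0$ and then $\delta\to0$, we also see that $h$ permutes the points $p_j$.

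The Hopf differentials extend by reflection across $\abs z=r$ and converge near this circle. So $z^2\Phi_h$ is holomorphic in the closed disk, real on its boundary, and zero at the origin. Hence $\Phi_h=0$. Since $J_h\ge0$, the map $h$ is holomorphic. It is a nonconstant limit of homeomorphisms, so it is univalent. By weak convergence in $W^{1,2}$ near the outer circle, its trace has modulus $1$. A univalent inner function is a M\"obius map, so $h$ maps $r\DD$ conformally onto $\DD$.

Thus the sum of the hyperbolic distances between the points $p_j$ is the same in $r\DD$ as in $\DD$. This is false, since each distance is larger in $r\DD$. So $\Omega_\epsilon$ and $\Omega_\epsilon^*$ have the required property for all small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
Suppose that $h_\epsilon=\epsilon u_\epsilon+iv_\epsilon$ are energy-minimal for a sequence $\epsilon\to0$, where $u_\epsilon+iv_\epsilon$ maps $\Omega$ onto $\Omega^*$. After passing to a subsequence and changing variables, we may assume that $\Omega\subset\DD$ is bounded by circles and that $\partial\DD$ corresponds to the outer boundary of the target. The functions $u_\epsilon$ and $v_\epsilon$ are harmonic and uniformly bounded, so we may assume that $v_\epsilon\to v$ locally uniformly. Then
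\[
\Phi_{h_\epsilon}=4\big(\epsilon^2(u_\epsilon)_z^2+(v_\epsilon)_z^2\big)\to4v_z^2 .
\]
Since $Q(\Omega)$ is finite-dimensional, $v_z^2\in Q(\Omega)$.

Fix $\rho<1$ such that the ring $\rho\le\abs z<1$ lies in $\Omega$. The image of the circle $\abs z=\rho$ under $h_\epsilon$ is a positively oriented Jordan curve surrounding all the holes. One hole has positive height, independent of $\epsilon$, so $v$ is not constant. Since $(v_\epsilon)_z$ has no zeros, neither does $v_z$, by Hurwitz's theorem.

The tangents of the circle and of its image both turn once. So $Dh_\epsilon$ is a contractible loop of invertible matrices along the circle. Hence $(v_\epsilon)_z$, and with it $v_z$, has winding number zero there. The function $F=z^2v_z^2$ is real on $\partial\DD$ and extends by reflection to $\rho\le\abs z\le1/\rho$. Its winding number is $2$ on the inner circle and therefore $-2$ on the outer one. By the argument principle it has $-4$ zeros in between, a contradiction.
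\end{proof}

\section{Open questions}

For smooth targets there can be energy-minimal diffeomorphisms that are not in tension; the radial minimizers between circular annuli in \cite{AIM} include examples. Theorem~\ref{unique} characterizes them and shows that they are determined by their foliations, but we do not describe which foliations occur.

\begin{question}
For a smoothly bounded $\Omega^*$, which nontangential foliations come from energy-minimal diffeomorphisms?
\end{question}

For $k=2$ the absence of slits does not depend on the shape of the target. Theorem~\ref{counter} rules out the most natural analogue in higher connectivity.

\begin{question}
Let $k\ge3$, and suppose that $\Omega$ admits an energy-minimal diffeomorphism onto every bounded conformal image of $\Omega^*$, in a fixed homotopy class. Must that class contain a conformal map?
\end{question}

\end{document}
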